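\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\BC}{\mathbb C}
\newcommand{\BP}{\mathbb P}
\newcommand{\BT}{\mathbb T}
\newcommand{\CB}{\mathcal B}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CO}{\mathcal O}
\newcommand{\CR}{\mathcal R}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fM}{\mathfrak M}
\newcommand{\sx}{\mathsf x}
\newcommand{\sfp}{\mathsf p}
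\newcommand{\End}{\on{End}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\IC}{\on{IC}}
\newcommand{\CC}{\on{CC}}
\newcommand{\uEnd}{\underline{\on{End}}}

\begin{document}

\title{Characteristic cycles on quiver varieties of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the characteristic cycles of the Intersection Cohomology sheaves,
and all the Euler obstructions, on the Nakajima quiver varieties of finite
types $D$ and $E$. The answer is expressed through eigenfunctions of the
Calogero--Sutherland operator at negative rational couplings. The proof turns
conormal vectors into arcs on a Kleinian singularity.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
The characteristic cycle of the IC sheaf of a stratified variety is a
combination of the conormal varieties of the strata. Its coefficients, the
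microlocal multiplicities, are usually much harder to find than the stalks.
S.~Evens and I.~Mirkovi\'c~\cite{em} found them for the affine Grassmannian
and for the nilpotent cone of $\mathfrak{sl}(n)$. There the Euler obstructions
vanish, and the multiplicities are the dimensions of the stalks.
M.~Finkelberg and D.~Kubrak~\cite{fk} proved the same vanishing for a class
of conical Poisson varieties on which a Hamiltonian torus has one fixed point.
This class contains the quiver varieties of type $A$. They observed that in
types $D,E$ the statement is false: already for a Kleinian singularity the
stalk has dimension 1 and the multiplicity is 2. To our knowledge, no
replacement has been proposed.

We solve the problem for all quiver varieties of finite type
(Theorem~\ref{main}). The multiplicities for a given framing $\lambda$ are
collected into a character $F_\lambda$ of the corresponding Lie algebra. The
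torus argument of~\cite{em,fk} reduces $F_\lambda$ to the fundamental
characters $F_i$, where no torus is left to use. We prove that the character
$F_c$ of the trivalent vertex is the Heckman--Opdam polynomial with coupling
$-1$. If $1,\ldots,p-1$ are the vertices of a leg of the Dynkin diagram, then
for $k<p$ the coefficient of $y^k$ in
$$(1+F_1y+\dots+F_ky^k)^{k/p}$$
is a Calogero--Sutherland eigenfunction with coupling $-k/p$. In type $E$ this
gives every multiplicity by a recursion like Freudenthal's. In type $D$ it
gives the closed formula $F_k=\sum_j(j+1)\on{ch}\Lambda^{k-2j}$. The value of
$F_c$ at the identity is a ratio of factorials; for $E_8$ it is Chebyshev's
number $30!/(6!\,10!\,15!)$. Since all the Euler obstructions follow, the
characteristic cycle of any complex constructible along the symplectic leaves
can be read off from its stalks. We do not treat the affine types $D,E$.

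\subsection{}
A point of a quiver variety gives a Cohen--Macaulay module on a Kleinian
singularity. In Section~\ref{mf} we show that a conormal vector gives an
endomorphism of this module. In Section~\ref{arcs} we present these modules
as syzygies of arcs, the endomorphism being the parameter on the arc. When
the singularity is smoothed, the arcs give rational curves in the flag
variety. The differential equation comes from the divisor of one function on
the space of such curves.

Several ingredients are borrowed. The modules come from the monads of
Kronheimer--Nakajima~\cite{kn}, and their relation to curves is due to
Artin--Verdier~\cite{av}. Deformations of these modules were studied by
Ishii~\cite{is}, and by means of curves in~\cite{fr}. The function just
mentioned is modelled on the equation of the boundary of the zastava space of
Braverman--Finkelberg~\cite{bf}. Lemma~\ref{nash} was suggested by the solution
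of the Nash problem by Fern\'andez de Bobadilla and Pe Pereira~\cite{fp}. The
form of the answer was suggested by the quantum cohomology of the minimal
resolution~\cite{bg} and its relation to extended affine Weyl
groups~\cite{bms}, although neither is used in the proof.

\section{Microlocal characters}

\subsection{Review of~\cite{em,fk}}
For a constructible complex $\CF$, let $c_S(\CF)$ be the multiplicity of the
conormal variety of a stratum $S$ in $\CC(\CF)$. We have
$c_S(\CF)=\sum_{S'}e_{S,S'}\chi_{S'}(\CF)$. Here $\chi_{S'}$ is the Euler
characteristic of the stalk, and $e_{S,S'}=c_S(\BC_{S'})$ is the Euler
obstruction, $\BC_{S'}$ being extended by zero. If $S$ is a point, then
\begin{equation}\label{link}
c_S(\CF)=\chi(\mathbb B,\CF)-\chi(\mathbb B\cap\xi^{-1}(\epsilon),\CF),
\end{equation}
where $\mathbb B$ is a small ball, $\xi$ is a function vanishing at $S$ with
generic differential, and $\epsilon\ne0$ is small~\cite[Chapter~9]{ks}. The
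method of~\cite{em,fk} is to choose $\xi$ invariant under a torus, and then to
compute the Euler characteristics on the fixed points.

\subsection{Setup}\label{setup}
Let $\fg$ be a simply laced simple Lie algebra of rank $r$, with Cartan
subalgebra $\fh$, simple roots $\alpha_i$, fundamental weights $\omega_i$ and
Coxeter number $h$. We put $\rho=\sum\omega_i$ and $(\alpha_i,\alpha_i)=2$. The
irreducible module $L(\lambda)$ has character $\chi_\lambda$.

Let $\lambda$ be dominant and let $\mu$ be a weight of $L(\lambda)$. Take
graded spaces $V,W$ with $\lambda=\sum\dim W_i\cdot\omega_i$ and
$\lambda-\mu=\sum\dim V_i\cdot\alpha_i$. Let $\CZ$ be the scheme of tuples
$(\zeta,B,I,J)$, where $(B,I,J)$ is a representation of the framed double
quiver with moment $\zeta\in\fh$. We have the families of quiver varieties
$$\pi:\ \fM=\CZ^{\on{stable}}/G_V\to\fM_0=\CZ/\!/G_V$$
over $\fh$, with fibres $\pi_\zeta:M_\zeta\to M_{0,\zeta}$. The variety
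$M_\zeta$ is smooth of dimension $(\lambda,\lambda)-(\mu,\mu)$, and
$\pi_\zeta$ is an isomorphism for regular $\zeta$. For $\zeta=0$ we write
$M(\lambda,\mu)\to M_0(\lambda,\mu)$. Let $\BT$ be the product of a maximal
torus of $G_W$ and the group of dilations of $(B,I,J)$. Let $U$ be the Zariski
tangent space of the scheme $M_0(\lambda,\mu)$ at its vertex $0$, so that
$U^*=\fm/\fm^2$. We fix a $\BT$-equivariant embedding $\fM_0\subset\fh\times U$.

We use the following results of Nakajima~\cite[Sections~3,~10]{n98},
\cite[Sections~3,~15]{n01}. The symplectic leaves $S_\nu$ of $M_0(\lambda,\mu)$
are indexed by the dominant $\nu$ with $\mu\le\nu\le\lambda$, and
$S_\lambda=\{0\}$. Transversally to $S_\nu$, the map $\pi_0$ is
$M(\nu,\mu)\to M_0(\nu,\mu)$. Finally,
$\pi_{0*}\BC[\dim]=\bigoplus_\nu L(\nu)_\mu\otimes\IC(\overline S_\nu)$.

For dominant $\mu$, let $c(\lambda,\mu)$ be the multiplicity of the cotangent
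fibre at the vertex in $\CC(\IC(M_0(\lambda,\mu)))$. If
$\Lambda_\nu\subset U\times U^*$ is the closure of $T^*_{S_\nu}U$, then
$$\CC(\IC(M_0(\lambda,\mu)))=\sum_\nu c(\nu,\mu)\,\Lambda_\nu.$$
For any $\mu$, let $m(\lambda,\mu)$ be the multiplicity of the same fibre in
$\CC(\pi_{0*}\BC[\dim])$. We define the {\em microlocal character}
$$F_\lambda=\sum_{\mu\ \text{dominant}}c(\lambda,\mu)\chi_\mu
=\sum_\mu m(\lambda,\mu)e^\mu,\qquad F_i=F_{\omega_i}.$$

\subsection{The main theorem}
Put $\Delta e^\mu=(\mu,\mu)e^\mu$ and $\partial_\alpha e^\mu=(\mu,\alpha)e^\mu$.
The Calogero--Sutherland operator with coupling $\kappa$ is
$$H_\kappa=\Delta+\kappa\sum_{\alpha>0}
\frac{1+e^{-\alpha}}{1-e^{-\alpha}}\,\partial_\alpha.$$
A Weyl group invariant sum $\sum n_\mu e^\mu$ with highest weight $\lambda$ is
an eigenfunction if and only if
\begin{equation}\label{freud}
\delta(\mu)\,n_\mu=2\kappa\sum_{\alpha>0}\sum_{j\ge1}
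(\mu+j\alpha,\alpha)\,n_{\mu+j\alpha},
\end{equation}
where $\delta(\mu)=|\lambda+\kappa\rho|^2-|\mu+\kappa\rho|^2$. In types $D,E$
we denote the trivalent vertex by $c$. A {\em leg} is a component of its
complement. The coefficient of $y^k$ is denoted by $[y^k]$.

\begin{thm}\label{main}
{\rm(a)} $F_{\lambda+\lambda'}=F_\lambda F_{\lambda'}$. If $\omega_i$ is
minuscule, then $F_i=\chi_{\omega_i}$.

{\rm(b)} In types $D,E$, the character $F_c$ is an eigenfunction of $H_{-1}$.
Number the vertices of a leg $1,\dots,p-1$, starting from its free end. Then
for $1\le k<p$,
$$[y^k]\,(1+F_1y+\dots+F_ky^k)^{k/p}$$
is an eigenfunction of $H_{-k/p}$.

{\rm(c)} In type $E$, part {\rm(b)} determines all the $F_i$, by induction
along each leg and the recursion~\eqref{freud}.

{\rm(d)} In type $D_r$ we have
$F_k=\sum_{j\ge0}(j+1)\on{ch}\Lambda^{k-2j}\BC^{2r}$ for $1\le k\le r-2$.
\end{thm}

Put $K_\lambda=\sum_\mu\chi(M(\lambda,\mu))e^\mu$. This is the character of a
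standard module over the quantum loop algebra~\cite{n01}, and it is known by
the Kirillov--Reshetikhin formula~\cite{n03}.

\begin{cor}\label{obstr}
The Euler obstructions $e(\nu,\nu')=e_{S_\nu,S_{\nu'}}$ are the coefficients of
the expansion $\prod_iF_i^{(\nu,\alpha_i)}=\sum_{\nu'}e(\nu,\nu')K_{\nu'}$.
\end{cor}

\proof
Passing to a slice, assume $\nu=\lambda$. The stalk of $\pi_{0*}\BC$ on
$S_{\nu'}$ has Euler characteristic $\chi(M(\nu',\mu))$, which gives the
expansion. It is unique, since $K_{\nu'}$ has highest term $e^{\nu'}$.
\qed

\subsection{Multiplicativity}

\begin{lem}\label{gen}
The ring $\BC[\fM_0]$ is generated by $\fh^*$ and the entries of $J\sfp I$, for
paths $\sfp$ in the double quiver. The class of such an entry in $U^*$ depends
only on the image of $\sfp$ in the preprojective algebra $\Pi_{\on{fin}}$.
\end{lem}

\proof
It suffices to work in $U^*$. A preprojective relation acts as $\pm IJ$, and the
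entries of $J\sfp IJ\sfp'I$ lie in $\fm^2$. This proves the second claim.
By~\cite[Theorem~1.3]{lu}, the invariants are generated by the above entries and
by traces of cycles. Every cycle of positive length is a sum of commutators in
$\Pi_{\on{fin}}$. Indeed, the affine preprojective algebra is Morita equivalent
to $\BC[a,b]\rtimes\Gamma$, where $\Gamma\subset\on{SL}(2)$ is the McKay group.
So its $HH_0$ is $\BC[a,b]^\Gamma$ in positive degrees, and is spanned there by
cycles through the affine vertex. Hence the trace of a cycle is a combination of
functions $\on{Tr}J\sfp I$.
\qed

\medskip\noindent{\em Proof of Theorem~\ref{main}(a).}
This is the argument of~\cite[Section~2]{fk}. Let $W=W'\oplus W''$, and let
$\mathsf A=\BC^\times$ scale $W'$. The Poisson bracket makes $U^*$ a Lie algebra.
Hamiltonian flows fix the vertex and preserve the leaves, so the set of generic
covectors is stable under $\exp(\on{ad}U^*)$. The Hamiltonian of $\mathsf A$
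gives an $\on{ad}$-semisimple element of $U^*$ with centralizer
$(U^*)^{\mathsf A}$. So the conjugates of $(U^*)^{\mathsf A}$ fill an open set,
and a general $\xi\in(U^*)^{\mathsf A}$ is generic.

Now compute~\eqref{link} on $M(\lambda,\mu)$ and pass to the fixed locus
$\bigsqcup M(\lambda',\mu')\times M(\lambda'',\mu'')$. By Lemma~\ref{gen}, $\xi$
has generic differential on each $M_0(\lambda',\mu')\times M_0(\lambda'',\mu'')$.
Characteristic cycles respect external products, so
$F_\lambda=F_{\lambda'}F_{\lambda''}$. The second claim holds because a minuscule
weight has no dominant weights below it.
\qed

\section{Conormal cycles}

\subsection{Specialization}
Let $N_\mu\subset\fh\times U\times U^*$ be the closure of the union of the
conormal bundles of the $M_\zeta\subset U$, for regular $\zeta$.

Let $\alpha$ be a positive root, and let $\zeta$ lie on the wall $\alpha=0$ and
on no other wall. There is one simple unframed representation with moment
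$\zeta$. It is rigid, of dimension $\alpha$. For $\nu=\mu+j\alpha$, let
$S_{\zeta,\nu}\subset M_{0,\zeta}$ be the stratum of sums of $j$ copies of it and
a simple framed representation. Transversally to this stratum, $\pi_\zeta$ is
the moment map of $T^*\on{Gr}(j,n)$, where $n=(\nu,\alpha)$. This is the slice
theorem, see~\cite[Section~4]{cb} and~\cite[Section~3]{n01}. Let $N_{\alpha,\nu}$
be the closure of the union of the conormal bundles of the $S_{\zeta,\nu}$. It
may be empty.

\begin{lem}\label{special}
All fibres of $N_\mu\to\fh$ have dimension $\dim U$. The fibre over $0$, as a
cycle, is $\sum_\nu m(\nu,\mu)\Lambda_\nu$. The divisor of the function $\alpha$
on $N_\mu$ is $\sum_j\binom{(\mu,\alpha)+2j}{j}N_{\alpha,\mu+j\alpha}$.
\end{lem}

\proof
Consider the section $(x,\xi)\mapsto d_x(\xi\circ\pi)$ of $T^*_{\fM/\fh}$ on
$\fM\times U^*$. Push its localized top Chern class forward to
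$\fh\times U\times U^*$. The image of the zero locus has isotropic fibres over
$\fh$. So the resulting cycle, of dimension $r+\dim U$, has no components over
the walls, and it equals $N_\mu$. The construction commutes with restriction to
a point $\zeta$. There it gives $\CC(\pi_{\zeta*}\BC[\dim])$, by the direct
image formula~\cite[Section~9.4]{ks}. Finally, the multiplicity of the vertex for
$T^*\on{Gr}(j,n)$ is $\binom nj$, by Theorem~\ref{main}(a) for $\mathfrak{sl}(2)$.
\qed

\subsection{Multidegrees}\label{multi}
Fix $\lambda$, an integer $d$, and a cocharacter of $\BT$. The cocharacter
grades all our rings. Assume that $\fh^*$ has degree $\hbar\ne0$, and that $U^*$
has no part of degree zero for any $\mu$. Let $\BC^\times$ act on the second
factor of $U\times U^*$ so that the pairing has degree $d$.

An invariant cycle $Z$ in a vector space has an equivariant class
$[Z]\in H^{2\on{codim}Z}_{\BC^\times}(\on{pt})=\mathbb Z$. For a linear subspace
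it is the product of the degrees of its equations. Let $\mathsf e\ne0$ be the
class of $\{0\}\subset U$, and put
$$n_\mu=[N_\mu]/\mathsf e,\qquad
n_{\alpha,\nu}=[N_{\alpha,\nu}]/\hbar\mathsf e,\qquad
s_\nu=[\Lambda_\nu]/\mathsf e.$$

These numbers do not depend on the embedding. Indeed, they are unchanged when a
linear summand is added to $U$, and the diagonal of two embeddings is carried to
either of them by an equivariant shear. By Lemma~\ref{gen}, the closures of
$S_\nu$ and of $\bigcup_\zeta S_{\zeta,\nu}$ do not depend on $\mu$. So neither
do $s_\nu$ and $n_{\alpha,\nu}$. Also $s_\lambda=1$. For
$\Phi=\sum_\mu n_\mu e^\mu$ and any $\alpha>0$, Lemma~\ref{special} gives
\begin{equation}\label{phi}
\Phi=\sum_\nu s_\nu F_\nu
=\sum_\nu n_{\alpha,\nu}\,e^\nu(1+e^{-\alpha})^{(\nu,\alpha)}.
\end{equation}

\begin{lem}\label{crit}
$\Phi$ is an eigenfunction of $H_\kappa$ provided that, for all $\mu$,
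\begin{equation}\label{key}
\delta(\mu)\,n_\mu=2\kappa\sum_{\alpha>0}\sum_j
j\binom{(\mu,\alpha)+2j}{j}n_{\alpha,\mu+j\alpha}.
\end{equation}
\end{lem}

\proof
The operator $\frac{1+e^{-\alpha}}{1-e^{-\alpha}}\partial_\alpha$ multiplies
$e^\nu(1+e^{-\alpha})^{(\nu,\alpha)}$ by $(\nu,\alpha)$. For $\nu=\mu+j\alpha$
this number is $(\mu,\alpha)+2j$. By~\eqref{phi} and~\eqref{key}, the coefficient
of $e^\mu$ in $H_\kappa\Phi$ is
$\bigl((\mu,\mu+2\kappa\rho)+\delta(\mu)\bigr)n_\mu
=(\lambda,\lambda+2\kappa\rho)n_\mu$.
\qed

\section{Matrix factorizations}\label{mf}

From now on $\fg$ is of type $D$ or $E$.

\subsection{Review of Kleinian singularities}\label{klein}
We recall some facts from~\cite{av,cs,cbh,kn,sl}. Let $\Pi$ be the deformed
preprojective algebra of the affine quiver over $\BC[\fh]$, the parameter being
zero on the imaginary root. The ring $\CO=e_0\Pi e_0$ is commutative. Its
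spectrum is a hypersurface $\CX=\{f=0\}\subset\fh\times\BC^3$ deforming
$X=\BC^2/\Gamma$. For regular $\zeta$ the fibre $X_\zeta$ is smooth, and
$\Pi_\zeta$ is Morita equivalent to $\CO_\zeta$. The modules $R_i=e_0\Pi e_i$ are
flat over $\fh$. For $i\ne0$ their fibres at $0$, also denoted $R_i$, are the
nonfree indecomposable maximal Cohen--Macaulay modules on $X$. We put
$R_\lambda=\bigoplus W_i\otimes R_i$, a module on $X$.

There is an equivariant simultaneous resolution $\CY\to\CX$, with vector bundles
$\CR_i$ that agree with $R_i$ off the exceptional locus. We choose it so that on
the central fibre $Y$ the dual $\CR_i^*$ is globally generated, of degree
$\delta_{ij}$ on the exceptional curve $C_j$. The fundamental cycle is
$\sum\on{rk}R_i\cdot C_i$. Sending $C_i$ to $\alpha_i$ identifies $H_2(Y_\zeta)$
with the root lattice, and the intersection form with $-(\ ,\ )$. If $\zeta$
lies on the single wall $\alpha=0$, then $X_\zeta$ has one node. Its exceptional
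curve $C_\alpha$ has class $\alpha$. The node carries one nonfree indecomposable
module $\mathsf L$, whose stable endomorphism ring $\uEnd(\mathsf L)$ is $\BC$.

The family $\CY$ is the equivariant semiuniversal deformation of $Y$. So it is
isomorphic to the Grothendieck resolution of the subregular slice. This gives an
equivariant map from $\CY$ to the flag variety $\CB$, which extends
$Y\subset T^*\CB\to\CB$ and takes $C_i$ to a line of class $\alpha_i$.

\subsection{The universal module}
Put $V_0=W_0=0$. Over $\CZ$ we have the monad of~\cite{kn},
$$\bigoplus_iV_i\otimes R_i\longrightarrow
\bigoplus_{i-j}V_i\otimes R_j\oplus\bigoplus_iW_i\otimes R_i\longrightarrow
\bigoplus_iV_i\otimes R_i,$$
where $i-j$ runs over the ordered pairs of adjacent affine vertices. It is
obtained by applying $e_0$ to a complex $\mathsf C$ of projective $\Pi$-modules.
For $\zeta=0$, this is the $\Gamma$-equivariant ADHM complex on $\BC^2$.

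At the origin of $\CZ$ the monad is the sum of $R_\lambda$ and the invariant part
of a Koszul resolution of $V$. The latter is exact because $V_0=0$. By the graded
Nakayama lemma, the monad has only middle cohomology, and this is free over
$\BC[\CZ]$ and commutes with base change. The group $G_V$ acts trivially on its
fibre $R_\lambda$. So it descends to a flat $\BT$-equivariant family $\CE$ over
$\fM_0$, with $\CE_0=R_\lambda$. The dilation grading induces a filtration on
each fibre $\CE_x$, with associated graded $R_\lambda$. A superscript $\le l$
refers to such filtrations.

\begin{lem}\label{module}
{\rm(a)} The Kodaira--Spencer map $U\to\Ext^1_X(R_\lambda,R_\lambda)$ is injective.

{\rm(b)} Up to free summands, the stalk of $\CE_x$ at the singular point is
$R_\nu$ for $x\in S_\nu$, and $\mathsf L^{\oplus(\nu,\alpha)}$ for
$x\in S_{\zeta,\nu}$. The Kodaira--Spencer map vanishes on $T_xS_{\zeta,\nu}$.

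{\rm(c)} Let $\zeta$ be regular and $x\in M_\zeta$. Then
$c_1(\CE_x)\cdot\beta=-(\mu,\beta)$ for $\beta\in H_2(X_\zeta)$. For $l\gg0$,
independently of $x$,
$$\dim\End(\CE_x)^{\le l}\ge\dim\End(R_\lambda)^{\le l}-\dim M_\zeta.$$
\end{lem}

\proof
(a) Write the ADHM differentials as
\begin{gather*}
v\mapsto((B_1-a)v,(B_2-b)v,Jv),\\
(v_1,v_2,w)\mapsto(B_1-a)v_2-(B_2-b)v_1+Iw.
\end{gather*}
Expand resolvents in powers of $a^{-1}$ and $b^{-1}$. The expressions
$w-J(B_1-a)^{-1}v_1$ and $w-J(B_2-b)^{-1}v_2$ give two trivializations of the
cohomology. As in~\cite{wi}, the transition matrix is
$1+J(B_2-b)^{-1}(B_1-a)^{-1}I$. All of this is graded and $G_V$-equivariant. So
it descends to $M_0(\lambda,\mu)$, and the series become finite modulo $\fm^2$.
Thus the deformation given by $u\in U$, pulled back to $\BC^2\setminus0$, has the
\v Cech class
$$\sum_{i,j\ge0}u(JB_2^jB_1^iI)\,a^{-i-1}b^{-j-1}\in
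\End W\otimes H^1(\BC^2\setminus0,\CO_{\BC^2}).$$
If this class vanishes, then $u=0$ by Lemma~\ref{gen}.

(b) The monad of an unframed representation is exact, by the above with $W=0$.
So we may assume that $x$ is a simple framed representation. Then the cokernel
of the last arrow of $\mathsf C_x$ has no nonzero finite dimensional quotient,
since such a quotient would give a proper $B$-stable subspace containing
$\on{im}I$. As $\Pi_\zeta$ is finite over its centre, this arrow is onto. Dually,
the first arrow is a split injection. Hence the middle term of the monad is the
sum of $\CE_x$ and the two outer terms. In the split Grothendieck group we get
$\CE_x=\sum_i(\nu,\alpha_i)R_i$ modulo free modules.

This proves the claim for $S_\nu$. At the node, $R_i$ contains $\mathsf L$ with
multiplicity $(\omega_i,\alpha)$. Indeed, these multiplicities form the dimension
vector of the simple module over $\Pi_\zeta=\End(\bigoplus R_i)$ killed by $e_0$.
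Finally, along the stratum $\CE$ is a direct summand of a constant family, so
its Kodaira--Spencer class is zero.

(c) The formula for $c_1$ is read off from the monad. Consider the filtered
complex $\CH=\Hom_{\Pi_\zeta}(\mathsf C_x,\mathsf C_x)$. Since $\mathsf C_x$ is
split, the cohomology of $\CH$ is $\End(\CE_x)$, in degree $0$. The complex
$\on{gr}\CH$ computes the $\Gamma$-equivariant self-extensions of
$(W\otimes\CO_{\BC^2})\oplus V[-1]$, with $V$ placed at the origin. Its
cohomology is $\End(R_\lambda)\oplus\on{Lie}G_V$ in degree 0, the space of all
$(B,I,J)$ in degree 1, and $\on{Lie}G_V$ in degree 2. So for $l\gg0$,
$$\chi(\CH^{\le l})=\dim\End(R_\lambda)^{\le l}-\dim M_\zeta,$$
and $\CH/\CH^{\le l}$ has cohomology only in degree 0. Therefore $\CH^{\le l}$
has cohomology only in degrees 0 and 1, and $H^0(\CH^{\le l})$ embeds in
$\End(\CE_x)^{\le l}$.
\qed

\subsection{Covectors and endomorphisms}
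Over $\BC[\fM_0\times\BC^3]$, the module $\CE$ has an equivariant free resolution
$P_1\to P_0$. It extends to a matrix factorization, that is, an odd homogeneous
endomorphism $Q$ of $P=P_0\oplus P_1$ with $Q^2=f$. Choose a homogeneous basis
of $P$. Let $\mathsf E$ be the space of even matrices over $\BC[\BC^3]$, and let
$Z_x\subset\mathsf E$ be the centralizer of $Q_x$. The even and odd cohomology
of $[Q_x,\cdot]$ are $\uEnd(\CE_x)$ and $\Ext^1(\CE_x,\CE_x)$. The resolution of
$\CE_x$ is strictly filtered, so we have exact sequences
\begin{equation}\label{lift}
0\to\Hom(P_0,P_1)_x^{\le l}\to Z_x^{\le l}\to\End(\CE_x)^{\le l}\to0.
\end{equation}

\begin{prop}\label{covector}
For $l\gg0$ there are an equivariant subbundle
$\CK\subset\fM_0\times\mathsf E^{\le l}$ with $\CK_0=Z_0^{\le l}$, and a surjective
bundle map $\xi:\CK\to\fM_0\times U^*$, equivariant up to a character independent
of $\mu$, with the following properties.

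{\rm(a)} If $(x,\varphi)\in N'_\mu:=\xi^{-1}(N_\mu)$, then $\varphi\in Z_x$. Thus
the pullback of $\CE$ to $N'_\mu$ has a tautological endomorphism $\varphi$.

{\rm(b)} If $x\in S_{\zeta,\nu}$ and $N_{\alpha,\nu}\subset N_\mu$, then the
preimage in $\CK_x$ of the conormal space of $S_{\zeta,\nu}$ maps onto
$\uEnd(\CE_x)=\mathfrak{gl}(n)$, where $n=(\nu,\alpha)$.
\end{prop}

\proof
Let $\on{pr}$ be an equivariant projection of the odd matrices onto
$[Q_0,\mathsf E^{\le l}]$. The map $\varphi\mapsto\on{pr}[Q_x,\varphi]$ on
$\mathsf E^{\le l}$ is onto for $x=0$. It is then onto for all $x$, because
dilations contract $\fM_0$. Let $\CK$ be its kernel. Clearly
$Z_x^{\le l}\subset\CK_x$.

Extend $Q$ to an equivariant matrix over $\fh\times U$. For $u\in U$, put
$$\langle\xi(x,\varphi),u\rangle=\on{Res}
\begin{bmatrix}\on{str}\bigl(\varphi\cdot\partial_uQ\cdot(dQ_x)^{\wedge3}\bigr)\\
\partial_1f,\ \partial_2f,\ \partial_3f\end{bmatrix}.$$
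Here $d$ and $\partial_i$ are taken along $\BC^3$, and the residue is the sum over
all critical points of $f_\zeta$. It is a regular function of $x$, since the
leading forms of the $\partial_if$ are a regular sequence. For $x=0$ it is the
Kapustin--Li pairing of $\uEnd(R_\lambda)$ with $\Ext^1(R_\lambda,R_\lambda)$,
which is nondegenerate~\cite[Section~3]{dm}. By Lemma~\ref{module}(a), $\xi$ is
onto at $0$, hence everywhere.

Let $\varphi\in Z_x$, and let $u$ be tangent to $M_{0,\zeta}$ at $x$ with zero
Kodaira--Spencer class. Then $\varphi\,\partial_uQ$ is a coboundary. Since
$[Q_x,\partial_iQ_x]=\partial_if$, the numerator lies in the Jacobian ideal. So
$\langle\xi(x,\varphi),u\rangle=0$.

For regular $\zeta$ this applies to all $u\in T_xM_\zeta$. Hence $Z_x^{\le l}$
lies in the fibre of $N'_\mu$ over $x$. That fibre has dimension
$\dim Z_0^{\le l}-\dim M_\zeta$. By Lemma~\ref{module}(c) and~\eqref{lift}, it
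equals $Z_x^{\le l}$. Taking closures, we get (a).

In (b), the preimage in question contains $Z_x^{\le l}$, by
Lemma~\ref{module}(b). For $l\gg0$, the leading term of a cocycle of degree $>l$
is a coboundary for $Q_0$. So $Z_x^{\le l}$ maps onto $\uEnd(\CE_x)$.
\qed

\section{Arcs}\label{arcs}

\subsection{Syzygies}
An arc on a singular surface and its lift to the minimal resolution are denoted
by the same letter. The next lemma is the construction of~\cite{av}. It holds for
any Kleinian singularity, including a node.

\begin{lem}\label{syz}
Let $\gamma$ be a nonconstant germ of an arc through the singular point. Up to
free summands, the kernel of a surjection $\CO_X^n\to\gamma_*\CO_{\BC}$ is
$\bigoplus_iR_i^{\oplus\gamma\cdot C_i}$.
\end{lem}

\proof
The kernel $\CG$ of $\CO_Y^n\to\gamma_*\CO_\BC$ is locally free, and $H^1(\CG)=0$.
The quotient $\CG^*/\CO_Y^n$ is finite over $X$, and $H^1(\CO_Y)=0$. So $\CG^*$ is
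globally generated. A bundle with these two properties is a sum of copies of
$\CO_Y$ and of the $\CR_i$, see~\cite{av,es}. The multiplicities are given by
$c_1(\CG^*)=[\gamma]$.
\qed

\subsection{A homogeneous arc}\label{homog}
Fix a leg and $k<p$ as in Theorem~\ref{main}(b), and put $\lambda=k\omega_1$. We
also allow $p=k=1$, in which case the vertex $1$ is $c$.

The projection $X\setminus0\to\BP^1/\Gamma$ extends to $\varpi:Y\to\BP^1/\Gamma$.
The curve $C_c$ is a section, and the legs lie in three fibres. Our leg
corresponds to a line in $\BC^2$ whose stabilizer has order $2p$. For $p=1$ we
take a general line. Choose coordinates $a,b$ diagonalizing the stabilizer, so
that the line is $b=0$. Its image in $Y$ has coordinate $a^{2p}$. It meets $C_1$
transversally and misses the other $C_i$. Define
$$\gamma_0:\BC\to X,\qquad a^{2p}=t^k,\quad b=0.$$
Then $\gamma_0\cdot C_i=(\lambda,\alpha_i)$. We give $a,b$ degree $k$ and $t$
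degree $z=2p$. Then $\gamma_0$ is equivariant, and $\hbar=2k$. Put
$\kappa=-\hbar/z=-k/p$.

The maximal ideal of $X$ has order $n_0=\on{rk}R_\lambda$ along $\gamma_0$. So $t$
satisfies a homogeneous monic equation $q_0\in\CO_X[t]$ of degree $n_0$. By
Lemma~\ref{syz} and a count of ranks,
\begin{equation}\label{ideal}
0\to R_\lambda\to\CO_X[t]/(q_0)\to\BC[t]\to0
\end{equation}
is exact. Multiplication by $t$ gives $\varphi_0\in\End(R_\lambda)$, with
characteristic polynomial $q_0$. Since $\BC[t]=\bigoplus_{j<k}t^j\BC[t^k]$, the
gradings of the $k$ copies of $R_1$ are shifted by $0,z,\ldots,(k-1)z$, up to a
common constant. These shifts and the $k$-th power of the dilation define a
cocharacter of $\BT$.

This cocharacter satisfies the assumptions of~\ref{multi}. Indeed, for a loop
$\sfp$ of length $\ell$ at the vertex 1, the entries of $J\sfp I$ have degrees
$k(\ell+2)+2pj$ with $|j|<k$. These are nonzero for $\ell=0$ and for $\ell\ge2p$.
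For $0<\ell<2p$ the relations along the leg give $\sfp=0$ in $\Pi_{\on{fin}}$.

Lift $\varphi_0$ to a homogeneous element of $\CK_0$. Twist the action on $\CK$ by
a character so that $o=(0,\varphi_0)$ is fixed. Then $\xi$ is equivariant for a
value of $d$ independent of $\mu$, and we use this $d$ in~\ref{multi}. Graded
projective modules are free, so $N'_\mu\cong N_\mu\times U'$ for a representation
$U'$. Hence $o\in N'_\mu$ and $[N'_\mu]=[N_\mu]$. Taking preimages under $\xi$
likewise preserves the classes of $\Lambda_\nu$ and $N_{\alpha,\nu}$. All these
classes may be computed in the $S^1$-equivariant cohomology of a small ball
around $o$.

\begin{lem}\label{family}
There are a neighbourhood $\mathcal U$ of $o$ in $N'_\mu$, a disc $\mathbb D$, and
an $S^1$-equivariant holomorphic family of arcs $\gamma_\sx:\mathbb D\to X_\zeta$,
$\sx=(x,\varphi)\in\mathcal U$, with $\gamma_o=\gamma_0$ and the following property.
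On a fixed neighbourhood of $0\in\CX$, the module $\CE_x$ is the kernel of a
surjection $\CO_\zeta^{n_0}\to\gamma_{\sx*}\CO_{\mathbb D}$, and $\varphi$ is
induced by a lift of multiplication by $t$.
\end{lem}

\proof
The sheaf $\CE$ is locally free off a set of fibrewise codimension 2. So $\varphi$
has a characteristic polynomial $q$ with regular coefficients, and $q(\varphi)=0$.
Taking the coefficient of $t^{n_0-1}$ identifies $\Hom_{\CO[t]}(\CE,\CO[t]/(q))$
with $\Hom_\CO(\CE,\CO)$. The latter commutes with base change, since
$\Ext^1(R_\lambda,\CO_X)=0$. So the inclusion in~\eqref{ideal} extends to a
homogeneous map $\CE\to\CO[t]/(q)$ over $N'_\mu$.

This map is injective on the fibre over $o$. So, near the origin of that fibre,
it is injective on all fibres and its cokernel is flat over $N'_\mu$. As an
analytic germ the cokernel is finite over $N'_\mu\times\BC_t$, and its restriction
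to $o\times\BC_t$ is free of rank one. Hence it is itself free of rank one. The
action of $\CO$ on it defines the arcs.
\qed

\subsection{Based maps}
Let $\fb_0\in\CB$ be the image of $\gamma_0(0)\in Y$. It is a fixed point. Choose
a $\BC^\times$-invariant open cell $U_-\fb_0$. By equivariance, it contains the
whole image of $\gamma_0$. For a root $\beta$, let $L_\beta$ be the homogeneous line
bundle of degree $(v,\beta)$ on curves of class $v$. The bundles $L_\beta$ with
$\beta>0$ are the subquotients of $T\CB$. The corresponding coordinates on the
cell have degrees $(\eta,\beta)$ for some weight $\eta$. We claim that
\begin{equation}\label{eta}
\eta=\hbar\rho-z\lambda.
\end{equation}
Indeed, the $\alpha_i$-component of a covector is a section of $L_{\alpha_i}^{-1}$
on $Y\subset T^*\CB$, of degree $\hbar$. It does not vanish at regular nilpotents.
Comparing intersection numbers, its divisor is $C_i$. So it has order
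$(\lambda,\alpha_i)$ along $\gamma_0$, and
$\hbar=(\eta,\alpha_i)+z(\lambda,\alpha_i)$.

\begin{lem}[cf.~\cite{bf}]\label{tau}
On the variety of maps $g:\BP^1\to\CB$ of class $v$ with $g(\infty)=\fb_0$ there is
a nowhere vanishing function $\tau$ with the following properties.

{\rm(a)} It is homogeneous of degree $h\bigl(2(\eta,v)+z(v,v)\bigr)$.

{\rm(b)} Let $g_s$ be a family of such maps over a punctured disc. Suppose that it
extends to the blow-up of the $(s,t)$-surface in $j$ ideals $(t-t_i(s),s^e)$, with
distinct $t_i(0)\in\BC$, and that each exceptional curve maps with class a root
$\alpha$. Then $\tau(g_s)$ has order $2hje$ at $s=0$.
\end{lem}

\proof
Consider the line
$$\mathcal D=\bigotimes_{\beta>0}\det R\Gamma(g^*L_\beta)\otimes
\det R\Gamma(g^*L_\beta^{-1})\otimes\det R\Gamma(\CO_{\BP^1})^{-2}.$$
The trivial bundle $\fg$ on $\CB$ is filtered, with subquotients $L_\beta^{\pm1}$
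and trivial line bundles. This gives an invariant trivialization $\sigma_1$ of
$\mathcal D$. The isomorphisms $g^*L_\beta\cong\CO((v,\beta))$, normalized at
$\infty$, give a second trivialization $\sigma_2$. Put $\tau=\sigma_1/\sigma_2$.

If the frame of $\CO(m)$ at $\infty$ has degree $-\epsilon$, then
$\det R\Gamma(\CO(m))$ has degree $-(m+1)\epsilon-zm(m+1)/2$. So $\sigma_2$ has
degree $-\sum_{\beta>0}\bigl(2(v,\beta)(\eta,\beta)+z(v,\beta)^2\bigr)$. Now (a)
follows from $\sum_{\beta>0}(v,\beta)(v',\beta)=h(v,v')$.

In (b), use the blow-up to extend $\mathcal D$ and $\sigma_1$ over $s=0$. Near an
exceptional curve, $g^*L_\beta$ differs from $\CO((v,\beta))$ by the $m$-th power of
the tautological bundle, where $m=(\alpha,\beta)$. For $m\ge0$, the direct image of
this power is an ideal of colength $em(m+1)/2$. For $m<0$, the direct image is
trivial and the first higher direct image has that length. Adding the contributions
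of $m$ and $-m$, we see that $\sigma_2$ has a pole of order
$je\sum_{\beta>0}(\alpha,\beta)^2=2hje$.
\qed

\subsection{The differential equation}

\begin{prop}\label{eigen}
For the grading of~\ref{homog}, $\Phi$ is an eigenfunction of $H_{-k/p}$.
\end{prop}

\proof
We verify~\eqref{key}. Shrink $\mathcal U$ so that, on an annulus near
$\partial\mathbb D$, all the $\gamma_\sx$ avoid the singular points and map to the
cell $U_-\fb_0\cong U_-$. As $U_-$ is unipotent, this loop factors uniquely as
$g_+g_-$, where $g_+$ is holomorphic inside, $g_-$ is holomorphic outside, and
$g_-(\infty)=1$. Both factors are holomorphic in $\sx$. For regular $\zeta$ we have
$X_\zeta=Y_\zeta$. Then $g_+^{-1}\gamma_\sx$ and $g_-\fb_0$ glue to a based map
$g_\sx:\BP^1\to\CB$.

The class of $g_\sx$ is $v=[\gamma_\sx]-[\gamma_0]\in H_2(\CY)$. So
$\gamma_\sx\cdot\beta=(\lambda-v,\beta)$. On the other hand,
$c_1(\CE_x)=-[\gamma_\sx]$ by Lemma~\ref{family}. Lemma~\ref{module}(c) now gives
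$v=\lambda-\mu$. By~\eqref{eta}, the function $\tau(g_\sx)$ has degree
$$h\bigl(2\hbar(\lambda-\mu,\rho)-z(|\lambda|^2-|\mu|^2)\bigr)=-hz\,\delta(\mu).$$
It is invertible off the walls. We compute its order along each remaining divisor
in the normalization of $\mathcal U$.

By Lemma~\ref{special}, such a divisor lies over a component of
$\xi^{-1}(N_{\alpha,\nu})$, for some $\nu=\mu+j\alpha$. Let $\sx$ be a general point
of it, and let $n=(\nu,\alpha)$. Suppose that $\gamma_\sx$ passes through the node at
the times $t_i$, meeting $C_\alpha$ with multiplicities $n_i$. By Lemmas~\ref{syz}
and~\ref{family}, $\CE_x$ is stably $\bigoplus\mathsf L^{\oplus n_i}$ at the node,
and $\varphi-t_i$ is stably nilpotent on the $i$-th summand. By
Proposition~\ref{covector}(b), $\varphi$ has $n$ distinct eigenvalues in
$\mathfrak{gl}(n)$. So there are $n$ passages, and all of them are transversal.

Take a curve $\sx(s)$ transversal to the divisor, and let $e$ be the order of
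$\alpha$ along it. Near the node, the family of surfaces is
$w_1w_2=w_3(w_3-\alpha)$, and $\CY$ is the blow-up of $(w_1,w_3)$. These are the
$2\times2$ matrices of trace $\alpha$ and determinant zero. After a conjugation, we
may assume that $w_1\circ\gamma_\sx$ has a simple zero at $t_i$. Let $t_i(s)$ be
the nearby zero. There $w_3$ is either identically $0$ or identically $\alpha$. In
the first case, the ideal $(w_1,w_3)$ pulls back to a principal ideal, and the map
to $\CY$ extends. In the second case, it pulls back to $(t-t_i(s),s^e)$. The map
then extends to the blow-up, and the exceptional curve goes isomorphically onto
$C_\alpha$.

Suppose that the second case occurs $j'$ times. Intersecting with the class
$\alpha$, we get $n-2j'=(\mu,\alpha)$. So $j'=j$. Since $g_+$ is holomorphic at
$s=0$, Lemma~\ref{tau}(b) applies. The order of $\tau$ along our divisor is thus
$2hj$ times the order of $\alpha$.

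It follows that $\tau$ is holomorphic on the normalization. By Lemma~\ref{special},
the direct image of its divisor is
$$2h\sum_{\alpha>0}\sum_jj\binom{(\mu,\alpha)+2j}{j}\,\xi^{-1}(N_{\alpha,\mu+j\alpha}).$$
The equivariant class of this cycle is $\deg\tau\cdot[N'_\mu]$. Dividing by
$-hz\,\mathsf e$, we obtain~\eqref{key}.
\qed

\subsection{Arcs near $\gamma_0$}

\begin{lem}\label{nash}
Let $\gamma:\overline{\mathbb D}\to X$ be holomorphic and uniformly close to
$\gamma_0$. Then $\alpha_c$ does not occur in $[\gamma]-[\gamma_0]\in H_2(Y)$.
\end{lem}

\proof
The function $u=(b/a)^p$ is a local coordinate on $\BP^1/\Gamma$, centred at the
point $\varpi\gamma_0$. Let $\Omega=\{|u|<\epsilon\}$ be a small disc which contains
$\varpi\gamma(\partial\mathbb D)$. The coefficient of $\alpha_c$ is the
intersection number of $\gamma$ with a fibre of $\varpi$ outside $\Omega$. Suppose
that it is nonzero. Then $\{t:\varpi\gamma(t)\notin\Omega\}$ is a nonempty compact
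subset of $\mathbb D$. For general $\epsilon$, its boundary avoids $\gamma^{-1}(0)$
and the critical points of $\varpi\gamma$. Let $\Sigma$ be an outermost boundary
curve, oriented counterclockwise, and let $\on{wn}$ be the winding number along
$\Sigma$.

The modulus $|u|$ is constant on $\Sigma$ and decreases outwards. So $\arg u$
strictly decreases along $\Sigma$. Hence $\on{wn}(u)\le-1$. Since the tangent of
$\Sigma$ turns once, we also have $\on{wn}(d\log u/dt)=-1$.

The form $\theta=a\,db-b\,da$ is regular on $Y$, being the contraction of the
symplectic form with the Euler field. Near $\gamma(\Sigma)$ it equals
$p^{-1}ab\,d\log u$. Counting the zeros of $\gamma^*\theta$ inside $\Sigma$, we get
$\on{wn}(ab)\ge1$. Since $(ab)^p=ua^{2p}$, it follows that
$\on{wn}(a^{2p})\ge p+1$.

Now take a homogeneous $G\in\BC[a,b]^\Gamma$ with $G(a,0)=a^{2pm}$, $m>0$. We may
assume that $G/a^{2pm}$ is an invertible function of $u$ on $\overline\Omega$. Then
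$m\on{wn}(a^{2p})$ is the number of zeros of $G\circ\gamma$ inside $\Sigma$. By
Rouch\'e's theorem, $G\circ\gamma$ has $mk$ zeros in $\mathbb D$. So $k\ge p+1$, a
contradiction.
\qed

\begin{cor}\label{support}
If $s_\nu\ne0$, then $\nu=\omega_{k_1}+\omega_{k_2}+\cdots$ for a partition
$k=k_1+k_2+\cdots$.
\end{cor}

\proof
The variety $\xi^{-1}(\Lambda_\nu)\subset N'_\nu$ has nonzero class, so it contains
the fixed point $o$. Take a point $\sx=(x,\varphi)$ of it near $o$, with
$x\in S_\nu$. By Lemmas~\ref{module}(b), \ref{syz} and~\ref{family}, we have
$\gamma_\sx\cdot C_i=(\nu,\alpha_i)$. Thus $[\gamma_\sx]-[\gamma_0]=\lambda-\nu$, and
this does not involve $\alpha_c$. Since $\nu$ is dominant, $\lambda-\nu$ is
supported on our leg, and is zero if $p=1$. The claim now follows from the
description of the dominant weights below $k\omega_1$ in type $A_{p-1}$.
\qed

\section{Calculation of the characters}

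\subsection{Proof of Theorem~\ref{main}(b)}
By~\eqref{phi}, Corollary~\ref{support} and part (a), we have
$\Phi=G(F_1,\ldots,F_k)$. Here $G$ is a polynomial, homogeneous of degree $k$ when
its $j$-th variable has degree $j$. For $k=1$ this says $\Phi=F_1$, and
Proposition~\ref{eigen} finishes the proof. This includes the vertex $c$.

Let $1<k<p$. Put $x_1=e^{\omega_1}$ and $x_{i+1}=x_ie^{-\alpha_i}$. In $\Phi$ and in
each $F_j$, keep only the weights which differ from the highest one by a
combination of $\alpha_1,\ldots,\alpha_{k-1}$. The corresponding quiver varieties
for $F_j$ are points, so $F_j$ becomes the elementary symmetric function
$e_j(x_1,\ldots,x_k)$. Thus $\Phi$ becomes $G(e_1,\ldots,e_k)=x_1^k+\cdots$. By
Proposition~\ref{eigen}, this symmetric polynomial satisfies~\eqref{freud} for
$\mathfrak{gl}(k)$. For a partition $\mu\ne(k)$ of $k$,
$$\delta(\mu)=2\sum_{i<j}\mu_i\mu_j+2\kappa\sum_j(j-1)\mu_j>0,$$
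because $\kappa>-1$. So the solution is unique up to a scalar. The one-row Jack
polynomial $[y^k]\prod_i(1+x_iy)^{-\kappa}$ is a solution~\cite[VI.10]{ma}. Since the
$e_j$ are algebraically independent, this determines $G$:
\begin{equation}\label{final}
\binom{k/p}{k}\Phi=[y^k]\,(1+F_1y+\dots+F_ky^k)^{k/p}.
\end{equation}
The binomial coefficient is nonzero, and $\Phi$ is an eigenfunction.
\qed

\subsection{Proof of Theorem~\ref{main}(c)}
Suppose that $F_1,\ldots,F_{k-1}$ are known. The right side of~\eqref{final} is
$(k/p)F_k$ plus known terms, and $F_k$ has highest term $e^{\omega_k}$. So we know
$n_\mu$ for all dominant $\mu$ except those with $\mu<\omega_k$. These are given
by~\eqref{freud}, provided that $\delta(\mu)\ne0$.

The reflections at the vertices $1,\ldots,p-1$, applied in turn, take
$\rho-p\omega_1$ to $\rho-\omega_c$. Hence
$$\delta(\mu)=\kappa^2\bigl(|\rho-\omega_c|^2-|\rho-(p/k)\mu|^2\bigr).$$
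We have $|\mu|^2\le|\omega_k|^2-2$ and
$|\omega_k|^2=(k/p)^2|\omega_c|^2+k(p-k)/p$. As $p\le5$, these give
$|(p/k)\mu|^2\le|\omega_c|^2-1$. For $E_6,E_7,E_8$ the triples
$(|\rho|^2,|\rho-\omega_c|^2,|\omega_c|^2)$ are
$$(78,\,42,\,6),\qquad(399/2,\,231/2,\,12),\qquad(620,\,380,\,30).$$
In each case $(|\rho|-|\rho-\omega_c|)^2>|\omega_c|^2-1$. The triangle inequality
gives $\delta(\mu)<0$.
\qed

\subsection{Proof of Theorem~\ref{main}(d)}
Let $x_i^{\pm1}$ be the weights of $\BC^{2r}$, and put
$$\sum_kG_ky^k=(1-y^2)^{-2}\prod_{i=1}^r(1+x_iy)(1+x_i^{-1}y).$$
We prove $F_k=G_k$ for $k\le r-2$, by induction on $k$ and for all $r$ at once.
The dominant weights below $\omega_k$ are the $\omega_m$ with $m=k-2j$, where
$\omega_0=0$. For $0<m<k$, the variety $M_0(\omega_k,\omega_m)$ is the variety
$M_0(\omega_{k-m},0)$ of type $D_{r-m}$. So $F_k-G_k$ is a constant, by induction.

Put $s=k/(r-2)$ and $\Phi'=[y^k](\sum G_jy^j)^s$. We claim that
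$H_{-s}\Phi'=-s^2r(r-2)\Phi'$. Let $u_i=x_i+x_i^{-1}$, $q(u)=u^2-4$ and
$\Psi=\prod_i(u-u_i)^s$. The substitution $u=-y-y^{-1}$ shows that $\Phi'$ is
proportional to $\on{Res}_{u=\infty}\Psi q^{-s-1/2}du$. On functions of the $u_i$,
$$H_{-s}=\sum_i\bigl(q(u_i)\partial_{u_i}^2+u_i\partial_{u_i}\bigr)
-2s\sum_{i\ne j}\frac{q(u_i)}{u_i-u_j}\,\partial_{u_i}.$$
Using $q(u_i)=q(u)-(u-u_i)(u+u_i)$, we find
$$\bigl(H_{-s}+s^2r(r-2)\bigr)\Psi=q\,\partial_u^2\Psi+(1-2s)u\,\partial_u\Psi
=q^{s+1/2}\,\partial_u\bigl(q^{1/2-s}\partial_u\Psi\bigr).$$
Taking the residue proves the claim.

By (b), $[y^k](1+\sum_{j=1}^kF_jy^j)^s$ is also an eigenfunction; for $k=r-2$ it
is $F_c$. It has the same highest term as $\Phi'$, and so the same nonzero
eigenvalue. The difference of the two is the constant $s(F_k-G_k)$, which $H_{-s}$
kills. Hence $F_k=G_k$.
\qed

\subsection{Examples}
Here we number the vertices as in Bourbaki. In type $E_6$, the
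recursion~\eqref{freud} gives the coefficients $1,6,30,120$ of $F_4$ at the weights
$\omega_4,\ \omega_1+\omega_6,\ \omega_2,\ 0$. The nonminuscule characters are
\begin{gather*}
F_2=\chi_{\omega_2}+2,\qquad F_3=\chi_{\omega_3}+2\chi_{\omega_6},\qquad
F_5=\chi_{\omega_5}+2\chi_{\omega_1},\\
F_4=\chi_{\omega_4}+2\chi_{\omega_1+\omega_6}+5\chi_{\omega_2}+5.
\end{gather*}
Each coefficient 2 belongs to a Kleinian singularity, and agrees with~\cite{fk}.
In $E_7$ we get $F_6=\chi_{\omega_6}+2\chi_{\omega_1}+3$, and in $E_8$ we get
$F_1=\chi_{\omega_1}+2\chi_{\omega_8}+3$. In type $D_r$, for $k\le r-2$, we have
$K_{\omega_k}=\sum_j\on{ch}\Lambda^{k-2j}\BC^{2r}$. So all the obstructions
$e(\omega_k,\omega_{k-2j})$ equal 1, by Corollary~\ref{obstr}.

\begin{cor}
Let $2a_1,2a_2,2a_3$ be the degrees of the basic invariants of $\Gamma$. The value of
$F_c$ at the identity is $h!/(a_1!\,a_2!\,a_3!)$. For $E_6,E_7,E_8$ this is
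$4620$, $1021020$, $77636318760$.
\end{cor}

\proof
For $\lambda=\omega_c$ and $\kappa=-1$, we have $\delta(\mu)\ne0$ for all dominant
$\mu<\omega_c$. This was shown above in type $E$, and it is immediate in type $D$.
So the Heckman--Opdam polynomial with highest term $e^{\omega_c}$ is regular at
$\kappa=-1$, and equals $F_c$ there. By~\cite{op}, its value at the identity is
$$\prod_{\alpha>0}\ \prod_{0\le j<(\omega_c,\alpha)}
\frac{\kappa(\rho,\alpha)+\kappa+j}{\kappa(\rho,\alpha)+j}\ \bigg|_{\kappa=-1}
=\prod_{\alpha>0}\frac{(\rho,\alpha)+1}{(\rho-\omega_c,\alpha)+1}.$$
The weights $2\rho$ and $2(\rho-\omega_c)$ are the semisimple elements of the regular
and subregular $\mathfrak{sl}(2)$-triples. In the numerator and in the denominator,
an irreducible summand of $\fg$ of dimension $2m-1$ contributes $m!$. For the regular
triple the numbers $m$ are the degrees $d_1,\ldots,d_{r-1},h$ of the Weyl group. For
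the subregular triple they are $d_1,\ldots,d_{r-1},a_1,a_2,a_3$, see~\cite{sl}.
\qed

\section{A conjecture}
For the highest root $\lambda$ of $D_4,E_6,E_7,E_8$, the numbers $m(\lambda,0)$ are
$6,8,9,10$. They are the Euler characteristics of the corresponding Kodaira fibres,
and also of the two-dimensional character varieties of these types. This suggests
the following interpretation of Theorem~\ref{main}, which we have not proved.

\begin{conj}
The number $m(\omega_i,\mu)$ is the Euler characteristic of the multiplicative quiver
variety~\cite{cbs}, with generic parameters, attached to the same framed quiver and
dimension vector as $M(\omega_i,\mu)$.
\end{conj}

\end{document}
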